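\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemm}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rema}[thm]{Remark}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\om}{\omega}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cD}{\mathcal{D}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title[Asymptotic stability for the Vlasov--Poisson--Lorentz system]{On the asymptotic stability of isotropic equilibria of the Vlasov--Poisson--Lorentz system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Vlasov--Poisson system on $\T^3$ with the Lorentz operator for Coulomb collisions of electrons with fixed ions, and with an arbitrary uniform magnetic field. The collision frequency is singular at zero velocity, and every isotropic distribution is an undamped steady state. We prove that small perturbations of any smooth non-increasing isotropic distribution with Gaussian decay converge to a nearby isotropic distribution. The electric field decays at the non-integrable rate $t^{-3/5}$. This rate is exact: we compute the leading term from the initial distribution at zero velocity and the Debye length of the final state. We also prove global existence and uniqueness of strong solutions for data of any size.
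\end{abstract}
\maketitle

\section{Introduction}

Two mechanisms are known to damp the electric field of a periodic plasma. Without collisions there is phase mixing. It acts near a large family of homogeneous equilibria, but it requires very smooth perturbations (\cite{MV}, \cite{BMM}) and can fail for rough ones \cite{LZ}. With collisions there is entropy production. It acts in Sobolev spaces, but the existing nonlinear stability theory is built on the fact that it selects a Maxwellian (\cite{Guo}, \cite{Bed}, \cite{CLN}).

Collisions of electrons with ions fit neither description. A heavy ion deflects an electron without changing its speed, so entropy is produced but no particular distribution of energies is preferred. These collisions dominate when the ions are highly charged. Our aim is to decide whether such a plasma is nonlinearly stable and how its electric field decays.

\subsection{The Vlasov--Poisson--Lorentz system}

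Write $v=r\om$, with $r=|v|$ and $\om\in\Sp^2$. Give $\T^3=(\R/2\pi\mathbb Z)^3$ and $\Sp^2$ their normalized measures. The electron distribution $F(t,x,v)\geq0$ solves
\begin{gather}
\partial_tF+v\cdot\nabla_xF+(E+v\times B)\cdot\nabla_vF=\frac{\nu}{r^3}\Delta_\om F,\qquad F(0)=F_{\rm in},\label{V}\\
E=-\nabla\phi,\qquad-\Delta\phi=\rho-\int\rho\,dx,\qquad\rho=\int F\,dv,\qquad\int\phi\,dx=0.\label{Po}
\end{gather}
Here $\nu>0$ and $B\in\R^3$ are constants and $\Delta_\om$ is the Laplacian of $\Sp^2$. The right side of \eqref{V} is the Lorentz operator. It is the Landau--Coulomb operator for collisions against a Dirac mass at $v=0$.

We call $F$ a \emph{strong solution} if \eqref{V} holds in distributions on $\{v\neq0\}$ and, on bounded time intervals,
\[
(1+r^2)F\in L^\infty_tL^4_xL^2_v,\qquad(1+r^2)\nabla_{x,v}F\in L^2_tL^4_xL^2_v.
\]
The field of such a solution is bounded. If $u$ has this regularity and solves \eqref{V} with a given bounded field and a source $S$, then for $w=1$ and $w=(1+r^2)^2$,
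\begin{equation}\label{L2}
\frac12\frac d{dt}\int wu^2+\nu\int\frac{w}{r^3}|\nabla_\om u|^2=\frac12\int u^2E\cdot\nabla_vw+\int wuS.
\end{equation}
To see this, insert a radial cutoff. It commutes with $\Delta_\om$, and the error near the origin is $O(\eta^{-1}\int_{r\leq\eta}u^2)$, which tends to zero by Hardy's inequality. Testing with $\min(F,0)$ shows in the same way that non-negativity is preserved.

Strong solutions are unique. Indeed, the difference $u=F_1-F_2$ has the source $(E_2-E_1)\cdot\nabla_vF_2$, and $\|E_2-E_1\|_{L^4}\lesssim\|(1+r^2)u\|_{L^2}$. Gronwall's inequality applied to \eqref{L2} gives $u=0$.

\subsection{Full vs.\ angular relaxation}

Let $P$ denote the average over $\om$, and put $u^\perp=P^\perp u=u-Pu$. The collisions damp $F^\perp$ at a rate of order $\nu r^{-3}$ and do not act on $PF$. Transport passes some of this damping to the spatial variations of $PF$: a slow electron of speed $r$ performs a random walk in $x$ with diffusivity $r^5/(6\nu)$. Thus the electrons which collide most often are the last to spread out. Their contribution to the Fourier mode $k$ of the density is of size
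\[
\int_{r\leq1}e^{-|k|^2r^5t/(6\nu)}\,dv\approx\Big(\frac{\nu}{|k|^2t}\Big)^{3/5}.
\]
So we should expect $\int_0^\infty\|E\|_{L^\infty}dt=\infty$. The perturbation does not decay either, since its homogeneous isotropic part is not damped at all. A general quadratic term could not be controlled in this situation, and the form of $E\cdot\nabla_vF$ will matter.

\subsection{The steady states}

Every function $\mu(r)$ is a steady state, and there are no others.

\begin{lemm}
A non-negative stationary strong solution depends only on $r$.
\end{lemm}

\begin{proof}
By \eqref{L2}, $F=PF$. The equation becomes $r\nabla_xF=\nabla\phi\,\partial_rF$. Multiplying by $4\pi r$ and integrating in $r$ gives $\nabla\rho=-4\pi\nabla\phi\int_0^\infty F\,dr$. Hence $\int|\Delta\phi|^2=\int\nabla\rho\cdot\nabla\phi\leq0$. So $\phi=0$ and $\nabla_xF=0$.
\end{proof}

For $k\in\mathbb Z^3\setminus\{0\}$ and $r>0$ define an operator on $L^2(\Sp^2)$ by
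\[
A_{k,r}=-irk\cdot\om-(\om\times B)\cdot\nabla_\om+\nu r^{-3}\Delta_\om.
\]
Its spectrum lies in $\{\Re z<0\}$ by Lemma \ref{semi} below. We call $\mu$ \emph{linearly stable} if it satisfies the Penrose condition
\begin{equation}\label{Pen}
\cD^\mu(k,z):=|k|^2-\int\frac{\mu'(r)}r\,(z-A_{k,r})^{-1}[irk\cdot\om]\,dv\neq0\qquad(k\neq0,\ \Re z\geq0).
\end{equation}
Since $A_{k,r}1=-irk\cdot\om$, an integration by parts gives
\begin{equation}\label{D0}
\cD^\mu(k,0)=|k|^2+\int\mu\,r^{-2}\,dv.
\end{equation}

\begin{lemm}\label{mono}
A smooth, rapidly decaying, non-increasing $\mu$ is linearly stable for all $\nu$ and $B$.
\end{lemm}

\begin{proof}
By \eqref{D0} we may take $z\neq0$, and we may assume $\mu\not\equiv0$. Let $(z-A_{k,r})u=irk\cdot\om$. Then $u$ is not constant. Averaging the equation gives $zPu=-P(irk\cdot\om\,u)$. Pairing it with $u$ then gives
\[
\Re(zPu)=\Re z\,\|u\|^2+\nu r^{-3}\|\nabla_\om u\|^2>0.
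\]
Hence $\Re(z\cD^\mu(k,z))>0$.
\end{proof}

We can now state our results. We write $\jp t=1+t$.

\begin{thm}[Main result near equilibrium]\label{main}
Let $\nu>0$, $B\in\R^3$, $q>0$, and let $n\geq3$ be an integer. Let $\mu(|v|)\geq0$ be smooth, with each derivative $O(e^{-3q|v|^2})$. Assume that $\mu$ is non-increasing or, more generally, linearly stable. There is $\epsilon_0>0$ with the following property. If $F_{\rm in}\geq0$ is of class $C^n$ and
\[
\epsilon:=\max_{|\alpha|\leq n}\ \sup_{x,v}\ e^{3q|v|^2}|\partial_{x,v}^\alpha(F_{\rm in}-\mu)|\leq\epsilon_0,
\]
then \eqref{V}--\eqref{Po} has a unique global strong solution, and:
\begin{enumerate}
\item $\|E(t)\|_{H^n}\lesssim\epsilon\jp t^{-3/5}$ for all $t\geq0$.
\item $F(t)$ converges in $L^1\cap L^2$ to a function $F_\infty(|v|)$, and $\|F_\infty-\mu\|_{L^1\cap L^2}\lesssim\epsilon$.
\item In $H^m(\T^3)$, for every $m<n+1$,
\[
\lim_{t\to\infty}\Big(\frac t\nu\Big)^{3/5}\phi(t)=c_*(\kappa^2-\Delta)^{-1}(-\Delta)^{-3/5}F_{\rm in}(\cdot,0).
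\]
Here $c_*=\frac{4\pi}5\,6^{3/5}\,\Gamma(\frac35)$, $\kappa^2=\int F_\infty|v|^{-2}dv$, and $(-\Delta)^{-3/5}$ annihilates constants.
\end{enumerate}
\end{thm}

\begin{thm}[Main result for large data]\label{large}
Let $\nu>0$ and $B\in\R^3$. Let $F_{\rm in}\geq0$ be of class $C^1$, with $F_{\rm in}+|\nabla_{x,v}F_{\rm in}|\leq Ce^{-q|v|^2}$ for some $C,q>0$. Then \eqref{V}--\eqref{Po} has a unique global strong solution. The quantities
\[
\|e^{q|v|^2/2}F\|_{L^\infty},\qquad\|E\|_{W^{1,\infty}},\qquad\|(1+|v|)^3\nabla_{x,v}F\|_{L^4}
\]
are bounded on bounded time intervals.
\end{thm}

\begin{rema}
The limit in (3) vanishes only if $F_{\rm in}(x,0)$ is independent of $x$. So the rate in (1) cannot be improved, even for analytic perturbations of a Maxwellian and arbitrarily small $\nu>0$. For $\nu=0$ and $B=0$ the field of a small analytic perturbation decays exponentially \cite{MV}. Our constants depend on $\nu$, and we make no claim of uniformity as $\nu\to0$. Equilibria with power-law tails are not covered.
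\end{rema}

\subsection{Comparison with earlier results}

Guo \cite{Guo} proved the stability of the Maxwellian for the Vlasov--Poisson--Landau system on $\T^3$; see \cite{DYZ} for the whole space. The dependence on $\nu$ was studied by Bedrossian \cite{Bed} for Fokker--Planck collisions, and by Chaturvedi, Luk and Nguyen \cite{CLN} and Zhao and Zi \cite{ZZ} for Landau collisions. Bedrossian and Wang \cite{BW} treated the linearized Fokker--Planck problem in a uniform magnetic field. In all these works the linearized collision operator has a finite-dimensional kernel and locally bounded coefficients. Neither is true of \eqref{V}.

The effect of electron--ion collisions on Landau damping has been studied by physicists through linear theory and simulation (\cite{Cal}, \cite{BBBT}, \cite{Jor}). The diffusion limit of kinetic equations with elastic collisions is the spherical harmonics expansion model \cite{BD}. Haskovec, Masmoudi, Schmeiser and Tayeb \cite{HMST} coupled that model to the Poisson equation. They constructed periodic weak solutions, and proved convergence to equilibrium for a one-dimensional Dirichlet problem. To our knowledge, Theorem \ref{main} is the first nonlinear stability theorem with a decay rate for \eqref{V}--\eqref{Po}.

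Large solutions of the collisionless system are global by the work of Pfaffelmoser \cite{Pf}, Schaeffer \cite{Sch}, Lions and Perthame \cite{LP} and, on the torus, Batt and Rein \cite{BR}. Bouchut \cite{Bou} treated Fokker--Planck collisions, and Wu \cite{Wu} studies moment propagation with gyroscopic forces and velocity diffusion. For Landau collisions see the local theory of Flynn \cite{Fl}. Our bound on the field in Theorem \ref{large} adapts the argument of \cite{Sch} and \cite{BR}. The additional ingredient is a derivative estimate which tolerates the singular factor $r^{-3}$.

\subsection{The ideas of the proofs}

Since $P\om=0$, the force $E\cdot\om\,\partial_r$ does not couple two isotropic functions. After integration by parts, each term it produces in the energy estimate contains a factor controlled by the dissipation. We therefore need only $E\in L^2_t$, and $3/5>1/2$. At large speeds the dissipation is too weak for this argument, and there we replace the kinetic energy by the total energy as a variable. The cost is a term containing $\partial_t\phi$, which is integrable in time although $\phi$ is not. The decay of $\phi$ comes from a Volterra equation. To find the leading term, we move the undamped part of the solution into the kernel of that equation.

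Rearranging the energy estimate around the damped factors, and absorbing the undamped modes into the linear operator, are techniques used by Elgindi \cite{El} for the porous medium equation. We also use hypocoercive cross terms (\cite{Vil}, \cite{DMS}), a time-dependent Gaussian weight \cite{DYZ}, and the combination of energy and Volterra estimates found in \cite{BMM} and \cite{CLN}. The total energy appears as a variable in \cite{BD} and, through a weight, in \cite{Guo}.

\subsection{Organization of the paper}

Section 2 contains the linear estimates. Theorem \ref{main} is proved in Section 3 and Theorem \ref{large} in Section 4. The appendix computes the constant $c_*$.

The substitution $F=\nu^{-1/4}F'(\nu^{1/4}t,x,\nu^{-1/4}v)$, $\phi=\nu^{1/2}\phi'(\nu^{1/4}t,x)$, $B=\nu^{1/4}B'$ reduces both theorems to the case $\nu=1$, which we assume from now on.

\section{The linearized equation and its decay}

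Put $\lambda(r)=r^5/(1+r^8)$. We often use the inequality $2\|u^\perp\|^2\leq\|\nabla_\om u\|^2$ on $\Sp^2$.

\begin{lemm}\label{semi}
There is $c>0$ such that, uniformly in $k\neq0$ and $r,t>0$, the operator $A=A_{k,r}$ satisfies
\begin{align}
\|e^{tA}\|&\lesssim e^{-c\lambda t},\label{s1}\\
\|Pe^{tA}P^\perp\|&\lesssim r^{3/2}t^{-1/2}e^{-c\lambda t},\label{s2}\\
\|P^\perp e^{tA}\|&\lesssim e^{-2t/r^3}+r^{3/2}t^{-1/2}e^{-c\lambda t}.\label{s3}
\end{align}
\end{lemm}

\begin{proof}
Let
\[
h=r^4|k|,\qquad\ell=\frac{r^{-3}h^2}{1+h^2}\in[\lambda,r^{-3}],\qquad\theta=\frac{\ell}{r|k|}=\frac h{1+h^2}.
\]
For $u=e^{tA}u(0)$ we have $\frac d{dt}\|u\|^2\leq-4r^{-3}\|u^\perp\|^2$ and $\partial_tPu=-irP(k\cdot\om\,u^\perp)$. Hence $I=\theta\Re(i\frac k{|k|}\cdot\om\,Pu,u^\perp)$ satisfies
\[
I'\leq-\frac\ell3|Pu|^2+C\ell\|u^\perp\|^2+C(\ell+\theta r^{-3}+\theta)|Pu|\,\|u^\perp\|.
\]
Each of $\ell$, $\theta r^{-3}$ and $\theta$ is $O(\ell^{1/2}r^{-3/2})$. For the last one this follows from $r^3\leq(1+h^2)^{1/2}$. Adding a small multiple of $I$ to $\|u\|^2$ gives $\|e^{tA}\|\lesssim e^{-2c\ell t}$ for some $c\in(0,1/2]$. This proves \eqref{s1}.

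The equation for $u^\perp$ gives
\begin{equation}\label{perp}
\frac d{dt}\|u^\perp\|\leq-2r^{-3}\|u^\perp\|+r|k||Pu|.
\end{equation}
Use \eqref{perp} when $h\leq1$, and the bound on $e^{tA}$ when $h\geq1$. The result is
\[
\|u^\perp(t)\|\leq e^{-2t/r^3}\|u^\perp(0)\|+C\min(1,h)e^{-2c\ell t}\|u(0)\|.
\]
Since $\min(1,h)\approx r^{3/2}\ell^{1/2}$ and $\ell^{1/2}e^{-c\ell t}\lesssim t^{-1/2}$, we get \eqref{s3}. We also get the bound \eqref{s2} for $P^\perp e^{tA}P$. The adjoint of $A$ is obtained by changing the signs of $k$ and $B$, so \eqref{s2} follows.
\end{proof}

For a function $u(x,v)$, let $T(t)u$ be the mean-zero function on $\T^3$ with Fourier coefficients $\int e^{tA_{k,r}}\hat u(k,v)\,dv$. Set
\[
[u]_m^2=\int\|u(\cdot,v)\|_{H^m}^2e^{qr^2}dv.
\]

\begin{prop}\label{dens}
For every $m\geq0$,
\begin{align}
\|T(t)u\|_{H^m}&\lesssim\jp t^{-3/5}\sup_ve^{qr^2}\|u(\cdot,v)\|_{H^m},\label{T1}\\
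\|T(t)u\|_{H^m}&\lesssim\jp t^{-13/20}[r^{-7/4}u]_m,\label{T2}\\
\|T(t)u\|_{H^m}&\lesssim\jp t^{-11/10}[u]_m\qquad\text{if }Pu=0,\label{T3}\\
\|T'(t)u\|_{H^{m-1}}&\lesssim\jp t^{-13/10}[u]_m.\label{T4}
\end{align}
\end{prop}

\begin{proof}
Note that $PA_{k,r}u=-irP(k\cdot\om\,u^\perp)$. For $t\leq1$ all four bounds follow from \eqref{s1}. For $t\geq1$ we use
\[
\int r^je^{-c\lambda t-qr^2}dv\lesssim t^{-(j+3)/5}\qquad(j\geq0),
\]
in which the region $r\geq1$ contributes less than any power of $1/t$. Minkowski's inequality, \eqref{s1} and the case $j=0$ give \eqref{T1}. The other bounds follow from the Cauchy--Schwarz inequality in $v$. For \eqref{T2} use \eqref{s1} and $j=7/2$. For \eqref{T3} use \eqref{s2} and $j=3$. For \eqref{T4} use \eqref{s3} and $j=5$; the first term of \eqref{s3} gives a rapidly decaying contribution.
\end{proof}

For an isotropic function $\mu$ define
\[
K_k^\mu(t)=-\int e^{tA_{k,r}}[ik\cdot\om]\,\mu'(r)\,dv.
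\]
Its Laplace transform is $\cD^\mu(k,z)-|k|^2$, and \eqref{T3} gives
\begin{equation}\label{K}
|K^\mu_k(t)|\lesssim|k|\,[\mu']_0\,\jp t^{-11/10}.
\end{equation}
We call a kernel $G$ on $[0,\infty)$ \emph{admissible} if $G\in L^1$ and $\jp tG(t)$ is bounded and tends to zero. Convolutions in time are taken over $[0,t]$.

\begin{prop}\label{volt}
Suppose that $[\mu']_0<\infty$ and that \eqref{Pen} holds. The solution of $|k|^2y+K_k^\mu*y=S$ is
\[
y=|k|^{-2}(S-G_k*S),
\]
where $\sup_k|G_k|$ is admissible and $1-\int_0^\infty G_k=|k|^2/\cD^\mu(k,0)$.
\end{prop}

\begin{proof}
Let $L_k=|k|^{-2}K^\mu_k$. The Paley--Wiener theorem \cite[Chapter 2, Theorem 4.1]{GLS} says the following: if $L\in L^1(0,\infty)$ and its Laplace transform omits the value $-1$ on $\{\Re z\geq0\}$, then there is $G\in L^1$ with $G+L*G=L$. This gives $G_k$, the formula for $y$, and the value of $\int G_k$. The equation shows that $G_k$ is bounded. Multiplying it by $t$ gives
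\[
tG_k=(\delta_0-G_k)*(\delta_0-G_k)*(tL_k).
\]
So each $G_k$ is admissible. For large $|k|$, \eqref{K} and the Neumann series give the uniform bound $|G_k|\lesssim\jp t^{-11/10}$.
\end{proof}

\subsection{A convolution lemma}

\begin{lemm}\label{conv}
\textup{(i)} Let $G$ be admissible and $y$ bounded. Then $\jp t^{3/5}\,G*(\jp\cdot^{-3/5}y)$ is bounded by $C_G\sup|y|$. If $y$ has a limit $y_\infty$, this function tends to $y_\infty\int_0^\infty G$.

\textup{(ii)} If $d\in L^2(0,\infty)$, then
\[
\jp t^{3/5}\int_0^t\jp{t-\tau}^{-13/20}\jp\tau^{-3/5}|d(\tau)|\,d\tau\lesssim\jp t^{-1/20}\|d\|_{L^2}+\|d\|_{L^2(t/2,t)}.
\]
\end{lemm}

\begin{proof}
Split each integral at $\tau=t/2$. In (i) the first part is at most $C\sup|y|\sup_{[t/2,t]}\jp\cdot|G|$, and dominated convergence applies to the second. In (ii) apply the Cauchy--Schwarz inequality to both parts, noting that both exponents exceed $1/2$.
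\end{proof}

\section{The proof of Theorem \ref{main}}

We obtain $\phi$ as a fixed point. Let $\mathcal B_\delta$ be the set of real mean-zero functions $\phi(t,x)$ with
\[
\sup_{t\geq0}\jp t^{3/5}\|\phi(t)\|_{H^{n+1}}+\|\partial_t\phi\|_{(L^1\cap L^2)(0,\infty;H^n)}\leq\delta.
\]
For $\phi\in\mathcal B_\delta$ put $a(t)=\|\phi(t)\|_{H^{n+1}}$ and $b(t)=\|\partial_t\phi(t)\|_{H^n}$. Then
\begin{equation}\label{ab}
\|a\|_{L^2\cap L^\infty}+\|b\|_{L^1\cap L^2}\lesssim\delta.
\end{equation}

\subsection{Energy estimates}

Let $\sigma(r)=r/(1+r^4)$, $R=\sigma\partial_r$ and $Z=(\nabla_x,R)$. Note that
\begin{equation}\label{sig}
\sigma\approx r^{-3/2}\lambda^{1/2},\qquad\lambda\leq r^{-3}.
\end{equation}
We use the norms
\[
\|u\|_{X_p}^2=\sum_{|\alpha|\leq n}\iint|Z^\alpha u|^2\,\frac{e^{pr^2}}{r^{5/2}}\,dx\,dv,\qquad
\|u\|_{Y_p}^2=\sum_{|\alpha|\leq n}\iint\frac{|\nabla_\om Z^\alpha u|^2}{r^3}\,\frac{e^{pr^2}}{r^{5/2}}\,dx\,dv.
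\]
The function $f_{\rm in}=F_{\rm in}-\mu$ satisfies $\|f_{\rm in}\|_{X_{5q}}\lesssim\epsilon$. Powers of $r$ at infinity will be absorbed by lowering $p$.

\begin{prop}\label{energy}
Let $\delta$ be small, $\epsilon\leq\delta$ and $\phi\in\mathcal B_\delta$. The linear equation \eqref{V} with $E=-\nabla\phi$ has a unique global strong solution $F=\mu+f$, and
\begin{equation}\label{en}
\sup_{t\geq0}\|f(t)\|_{X_{2q}}+\|f\|_{L^2(0,\infty;Y_{2q})}\lesssim\delta.
\end{equation}
Moreover, $\nabla_xf\in L^2((0,\infty)\times\T^3\times\Sigma)$ for every compact $\Sigma\subset\R^3\setminus\{0\}$.
\end{prop}

\begin{proof}
Uniqueness follows from \eqref{L2}.

\medskip\noindent\emph{Step 1: A new speed variable.}
Fix a smooth function $\chi$ with $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. Define $s=s(t,x,r)$ by
\[
r^2=s^2-2\chi(s)\phi(t,x).
\]
For small $\delta$ this is a diffeomorphism of $(0,\infty)$, equal to the identity on $(0,1]$. The derivatives $\partial_r$ and $\partial_{x_i}$ become
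\[
\frac r{s-\chi'\phi}\,\partial_s\qquad\text{and}\qquad\partial_{x_i}+\frac{\chi\,\partial_i\phi}{s-\chi'\phi}\,\partial_s.
\]
Composition with this map, or with its inverse, is bounded from $X_{p+q}$ to $X_p$ and from $Y_{p+q}$ to $Y_p$. Indeed, the map does not involve $\om$, and the chain rule produces only powers of $s\geq1$ and derivatives of $\phi$. Those of order less than $n$ are bounded. One of order $n$ lies in $L^2_x$, and it multiplies a first derivative of the function, which lies in weighted $L^\infty_xL^2_v$ because $n\geq3$. In the same way, $\mu(s)-\mu(r)$ is $O(a)$ in $X_{4q}$.

Write $F(t,x,r\om)=\mu(s)+g(t,x,s\om)$. Then $\|g(0)\|_{X_{4q}}\lesssim\delta$. For the rest of this proof $\sigma$, $\lambda$, $R$ and the norms are taken in the variable $s$. Along the Vlasov characteristics $\frac d{dt}(r^2+2\phi)=2\partial_t\phi$, and so
\[
\dot s=\frac{\chi\,\partial_t\phi-(1-\chi)\,r\om\cdot\nabla\phi}{s-\chi'\phi}.
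\]
Therefore \eqref{V} is equivalent to
\begin{equation}\label{g}
\partial_tg=Ag+N(\mu+g),
\end{equation}
where
\begin{gather*}
A=-s\om\cdot\nabla_x-(\om\times B)\cdot\nabla_\om+s^{-3}\Delta_\om,\\
N=c_0R+c_1\om\cdot\nabla_x+c_2\cdot\nabla_\om+(c_3\cdot\om)R+c_4\Delta_\om,\\
c_0=\frac{-\chi\,\partial_t\phi}{\sigma\,(s-\chi'\phi)},\quad c_1=s-r,\quad c_2=\frac{\nabla\phi}r,\quad c_3=\frac{(1-\chi)r\nabla\phi}{\sigma\,(s-\chi'\phi)},\quad c_4=\frac1{r^3}-\frac1{s^3}.
\end{gather*}
The coefficients do not depend on $\om$, and $c_0,c_1,c_4$ vanish for $s\leq1$. Since $H^n$ is an algebra, for $j\leq n$ we have
\begin{equation}\label{coef}
\|R^jc_0\|_{H^n_x}\lesssim bs^2,\qquad\sum_{i=1}^3\|R^jc_i\|_{H^n_x}\lesssim\frac as,\qquad\|R^jc_4\|_{H^n_x}\lesssim\frac a{s^3}.
\end{equation}

Steps 2--4 use only \eqref{ab} and \eqref{coef}. In them we assume that $g$ is smooth and supported in a compact range of $s>0$. Let
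\[
p(t)=4q-K\int_0^t(a^2+b),\qquad W=s^{-5/2}e^{p(t)s^2}.
\]
We will fix $K$ large and then take $\delta$ so small that $p\geq3q$. The constants below do not depend on $K$. Let $(\cdot,\cdot)$ and $\|\cdot\|$ refer to the measure $Ws^2\,ds\,d\om\,dx$. The function $\partial_s(\sigma s^2W)/(s^2W)$ is bounded, so the adjoint of $R$ is $-R$ plus a bounded function of $s$. For $0\leq j\leq n$ put
\begin{align*}
\cE_j&=\sum_{|\beta|\leq n-j}\|\partial_x^\beta R^jg\|^2,&D_j&=\sum_{|\beta|\leq n-j}\|s^{-3/2}\nabla_\om\partial_x^\beta R^jg\|^2,\\
\cM_j&=\sum_{|\beta|\leq n-j}\|s\,\partial_x^\beta R^jg\|^2,&H_j&=\sum_{|\beta|\leq n-1-j}\|\lambda^{1/2}\nabla_x\partial_x^\beta R^jPg\|^2,
\end{align*}
with $H_n=0$. Letters without a subscript denote the sums over $j$.

\medskip\noindent\emph{Step 2: The linear commutators.}
The function $u=\partial_x^\beta R^jg$ solves
\[
\partial_tu=Au+C_u+\partial_x^\beta R^jN(\mu+g),
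\]
where $C_u$ is a finite sum of terms
\[
\gamma_1(s)\,\om\cdot\nabla_xu'+\gamma_2(s)\Delta_\om u',\qquad u'=\partial_x^\beta R^ig,\quad i<j,
\]
with $|\gamma_1|+|R\gamma_1|\lesssim\sigma$ and $|\gamma_2|\lesssim s^{-3}$. By \eqref{sig},
\[
|(\gamma_2\Delta_\om u',u)|+|(\gamma_1\om\cdot\nabla_xu',u^\perp)|\lesssim(D_i+H_i)^{1/2}D_j^{1/2}.
\]
Since $P\om=0$, the only other term is $(\gamma_1\om\cdot\nabla_xu'^\perp,Pu)$. The factor $Pu$ need not be damped, so we exchange a radial derivative with a spatial one. Write $u=Ru''$ with $u''=\partial_x^\beta R^{j-1}g$, and integrate by parts in $x$ and in $s$:
\[
|(\gamma_1\om\cdot\nabla_xu'^\perp,RPu'')|\lesssim\big(\sigma(|Ru'^\perp|+|u'^\perp|),|\nabla_xPu''|\big)\lesssim(D_{i+1}+D_i)^{1/2}H_{j-1}^{1/2}.
\]
Thus, apart from the terms containing $N$,
\begin{equation}\label{lin1}
\frac12\cE_j'+\frac12D_j+\frac12|p'|\cM_j\leq C\sum_{i<j}(D_i+H_i).
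\end{equation}

\medskip\noindent\emph{Step 3: The cross terms.}
Let $\theta=\lambda/s=s^4/(1+s^8)$. Then
\begin{equation}\label{theta}
\theta(1+s^{-3})\lesssim\lambda^{1/2}s^{-3/2},\qquad\theta\sigma\leq\lambda,\qquad\theta s^{-1}\lesssim\lambda^{1/2},\qquad\theta(1+s^2)\lesssim1.
\end{equation}
Let $I_j$ be the sum of $(\theta\,\om\cdot\nabla_xPu,u^\perp)$ over $u=\partial_x^\beta R^jg$ with $|\beta|\leq n-1-j$. Then $|I_j|\lesssim\cE_j$ and
\begin{equation}\label{cross}
I_j'=\sum_u\Big[(\theta\,\om\cdot\nabla_xPu,\partial_tu)-(\theta P\partial_tu,\om\cdot\nabla_xu^\perp)\Big]+O(|p'|\cM_j).
\end{equation}
The part $-s\om\cdot\nabla_xPu$ of $Au$ contributes $-H_j/3$. In all other terms we move the angular derivatives onto the factors $1$ and $\om$. By \eqref{sig} and \eqref{theta}, the rest of $Au$ contributes $O(D_j+H_j^{1/2}D_j^{1/2})$. Each term of $C_u$ contributes $O((D_j+H_j)^{1/2}(D_i+H_i)^{1/2})$. Thus, apart from the terms containing $N$,
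\begin{equation}\label{lin2}
I_j'+\frac16H_j\leq CD_j+C\sum_{i<j}(D_i+H_i)+C|p'|\cM_j.
\end{equation}
Set $\mathcal G=\sum_j\eta_1^j(\frac12\cE_j+\eta_0I_j)$, choosing first $\eta_0$ and then $\eta_1$ small. Then $\mathcal G\approx\cE$, and \eqref{lin1} and \eqref{lin2} give
\[
\mathcal G'+c(D+H)+cK(a^2+b)\cM\leq\text{the terms containing }N.
\]

\medskip\noindent\emph{Step 4: The terms containing $N$.}
At fixed $(t,s)$ write $|u|_n^2=\sum_{|\alpha|\leq n}\|Z^\alpha u\|^2_{L^2(\T^3\times\Sp^2)}$. Expand $(Z^\alpha Ng,Z^\alpha g)$ by Leibniz' rule. In the terms with $c_0$, $c_1$ and $c_3$, all of $Z^\alpha$ may fall on $g$. In that case we integrate by parts once, in $s$ or in $x$. After this no factor carries more than $n$ derivatives $Z$. Every product is then controlled by \eqref{coef} and the rule $H^i\cdot H^j\subset L^2(\T^3)$ for $i,j\geq0$, $i+j\geq2$. In each product $i+j\geq n-1\geq2$.

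The terms with $c_1$ and $c_3$ contain a single factor $\om$. For functions $U,V$ on $\Sp^2$,
\begin{equation}\label{null}
|P(\om UV)|\leq\|U^\perp\|\,\|V\|+\|U\|\,\|V^\perp\|.
\end{equation}
The term with $c_2$ already contains $\nabla_\om$, and in the term with $c_4$ we integrate by parts on $\Sp^2$. At fixed $s$ the total, including $N\mu$, is therefore bounded by a constant times
\[
\frac as\,(|g|_n+|R\mu|_n)\,|\nabla_\om g|_n+\frac a{s^3}|\nabla_\om g|_n^2+bs^2(|g|_n+|R\mu|_n)\,|g|_n.
\]

In \eqref{cross} only $|\alpha|\leq n-1$ occurs, and $Z^\alpha N(\mu+g)$ is tested only against $1$ and $\om$. These moments are bounded in $L^2_x$ by a constant times
\[
(as^{-1}+bs^2)(|g|_n+|R\mu|_n)+as^{-3}|\nabla_\om g|_n.
\]
They are multiplied by $\theta|\nabla_xu|$, and $\|\lambda^{1/2}\nabla_xu\|^2\lesssim D+H$.

Now integrate in $s$, using \eqref{theta} and $s^{-1}\leq(1+s^2)^{1/2}s^{-3/2}$. The terms containing $N$ are bounded by a constant times
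\[
a(D+H)+a(1+\cE+\cM)^{1/2}(D+H)^{1/2}+b(\cE^{1/2}+\cE+\cM).
\]
For small $\delta$, Young's inequality gives
\[
\mathcal G'+\frac c2(D+H)+cK(a^2+b)\cM\leq C(a^2+b)(\cE+\cM)+Ca^2+Cb\,\cE^{1/2}.
\]
Fix $K=C/c$. By \eqref{ab} and Gronwall's inequality,
\begin{equation}\label{eng}
\sup_{t\geq0}\cE+\int_0^\infty(D+H)\,dt\lesssim\delta^2.
\end{equation}

\medskip\noindent\emph{Step 5: Existence.}
Mollify the $c_i$ in $(t,x)$ and multiply them by $\zeta(l^{-1}\log s)$, where $\zeta\in C_c^\infty(\R;[0,1])$ equals $1$ near $0$ and $l\to\infty$. The bounds \eqref{ab} and \eqref{coef} hold uniformly, with $a$ and $b$ mollified. Approximate $g(0)$ in $X_{4q}$ by smooth functions with compact support in $s>0$.

Equation \eqref{g} is now a linear equation with smooth coefficients, and its second-order part is a positive multiple of $\Delta_\om$. There is no transport in $s$ outside a compact interval. The standard vanishing viscosity construction gives a smooth solution supported in a compact range of $s$, and \eqref{eng} applies to it. A weak limit solves \eqref{g} and satisfies \eqref{eng}. Returning to the variable $r$ gives \eqref{en}. The bound on $\nabla_xf$ follows from the bound on $\int(D+H)$, the chain rule and $a\in L^2$.
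\end{proof}

\subsection{Decay of $\phi$ and integrability of $\partial_t\phi$}

Let $\phi\in\mathcal B_\delta$ and let $f$ be given by Proposition \ref{energy}. Duhamel's formula on each sphere $|v|=r$ gives
\begin{equation}\label{duh}
\hat\rho_k=-K_k^\mu*\hat\phi_k+\hat S_k\qquad(k\neq0),
\end{equation}
where $S=T(t)f_{\rm in}+S_1+S_2$ and
\[
S_i(t)=\int_0^tT(t-\tau)Q_i(\tau)\,d\tau,\qquad Q_1=\nabla\phi\cdot\nabla_vf^\perp,\qquad Q_2=(\om\cdot\nabla\phi)\,\partial_rPf.
\]

\begin{prop}\label{source}
We have
\[
\sup_{t\geq0}\jp t^{3/5}\|S(t)\|_{H^{n-1}}+\|\partial_tS\|_{(L^1\cap L^2)(0,\infty;H^{n-2})}\lesssim\epsilon+\delta^2.
\]
Moreover, $\|S_1(t)\|_{H^{n-1}}=o(t^{-3/5})$ as $t\to\infty$.
\end{prop}

\begin{proof}
The term $T(t)f_{\rm in}$ is covered by \eqref{T1} and \eqref{T4}. Put $d(t)=\|f(t)\|_{Y_{2q}}$, so that $\|d\|_{L^2}\lesssim\delta$ and $\|ad\|_{L^1\cap L^2}\lesssim\delta^2$. Near $r=0$, the quantity $d$ controls $r^{-11/4}Z^\alpha f^\perp$ and $r^{-11/4}\nabla_\om Z^\alpha f$ in $L^2$.

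\medskip\noindent\emph{The term $S_1$.}
Since $\nabla_v=\sigma^{-1}\om R+r^{-1}\nabla_\om$,
\begin{equation}\label{Q1}
[r^{-7/4}Q_1]_{n-1}+[Q_1]_{n-1}\lesssim ad.
\end{equation}
Both claims about $\|S_1\|_{H^{n-1}}$ follow from \eqref{T2} and Lemma \ref{conv}(ii). For the time derivative we differentiate the kernel:
\[
\partial_tS_1=T(0)Q_1(t)+\int_0^tT'(t-\tau)Q_1(\tau)\,d\tau.
\]
By \eqref{T2}, \eqref{T4} and Young's inequality this is $O(\delta^2)$ in $(L^1\cap L^2)H^{n-2}$.

\medskip\noindent\emph{The term $S_2$.}
Here $PQ_2=0$ and $[\partial_rPf]_{n-1}\lesssim\|f\|_{X_{2q}}\lesssim\delta$. So \eqref{T3} and Lemma \ref{conv}(i) give $\|S_2\|_{H^{n-1}}\lesssim\delta^2\jp t^{-3/5}$. This time we differentiate the source:
\[
\partial_tS_2=T(t)Q_2(0)+\int_0^tT(t-\tau)\partial_\tau Q_2(\tau)\,d\tau.
\]
With $J=P(\om f^\perp)$, the spherical average of \eqref{V} reads
\[
\partial_tPf=-r\operatorname{div}_xJ+r^{-2}\nabla\phi\cdot\partial_r(r^2J).
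\]
Hence $\partial_r\partial_tPf$ involves at most two derivatives $Z$ of $f^\perp$, with coefficients $O(r^{-2})$ near $r=0$. It follows that $[\partial_r\partial_tPf]_{n-2}\lesssim d$, and therefore
\[
[\partial_tQ_2]_{n-2}\lesssim\delta b+ad.
\]
The right side is $O(\delta^2)$ in $L^1\cap L^2$. We conclude by \eqref{T3} and Young's inequality.
\end{proof}

Define a real mean-zero function $\psi=\Psi(\phi)$ by
\[
|k|^2\hat\psi_k+K_k^\mu*\hat\psi_k=\hat S_k.
\]
By Proposition \ref{volt}, $|k|^2\hat\psi_k=\hat S_k-G_k*\hat S_k$, and so
\[
|k|^2\partial_t\hat\psi_k=\partial_t\hat S_k-G_k*\partial_t\hat S_k-G_k\hat S_k(0).
\]
Since $\sup_k|G_k|$ is admissible, Proposition \ref{source} and Lemma \ref{conv}(i) show that $\psi\in\mathcal B_{C_0(\epsilon+\delta^2)}$ for some $C_0\geq1$. Take $\delta=2C_0\epsilon$. For small $\epsilon$, the map $\Psi$ sends $\mathcal B_\delta$ to itself.

Give $C([0,\infty);H^n)$ the topology of locally uniform convergence. The set $\mathcal B_\delta$ is convex. It is compact by the Arzel\`a--Ascoli theorem and weak lower semicontinuity of the norms.

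To prove that $\Psi$ is continuous, let $\phi^l\to\phi$. Then $\nabla\phi^l\to\nabla\phi$ locally uniformly. By \eqref{en} and uniqueness for the linear equation, $f^l\to f$ weakly. So each $\hat S_k^l(t)$ converges boundedly to $\hat S_k(t)$, and each $\hat\psi^l_k(t)$ converges to $\hat\psi_k(t)$. Compactness gives $\psi^l\to\psi$.

The Schauder--Tychonoff theorem now provides a fixed point $\phi$. By \eqref{duh} it satisfies $|k|^2\hat\phi_k=\hat\rho_k$, which is \eqref{Po}. This proves global existence and part (1).

\subsection{Convergence of the distribution function}

Let $\bar f(t,r)=\int Pf\,dx$. Then $\partial_t\bar f=\int PQ_1\,dx$. By \eqref{Q1}, $\bar f$ converges in the norm $[\cdot]_0$ to a function $f_\infty(r)$.

Fix a shell $\Sigma=\{r_1\leq r\leq r_2\}$ with $r_1>0$, and let $u=f-\bar f$. By Proposition \ref{energy} and Poincar\'e's inequality, $u$ and $\nabla_\om u$ lie in $L^2((0,\infty)\times\T^3\times\Sigma)$. By the equation and $a\in L^2$, the derivative $\partial_tu$ is square integrable in $(t,x,r)$ with values in $H^{-1}(\Sp^2)$. Hence $\|u\|_{L^2(\T^3\times\Sigma)}^2$ and its derivative are both integrable on $(0,\infty)$, and this norm tends to zero.

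So $f\to f_\infty$ in $L^2$ on each shell. By interpolation with \eqref{en}, the same is true of $\partial_rf$. The weights in $X_{2q}$ are strictly stronger, both at $r=0$ and at infinity, than those needed to bound $[f]_0+[\partial_rf]_0$. Therefore
\begin{equation}\label{lim}
[f(t)-f_\infty]_0+[\partial_r(f(t)-f_\infty)]_0\to0,\qquad\|f_\infty\|_{X_{2q}}\lesssim\epsilon.
\end{equation}
This proves part (2), with $F_\infty=\mu+f_\infty$.

\subsection{End of the proof}

The term $S_2$ has the same order of decay as $\phi$, so it affects the leading term. Write
\[
Q_2=(\om\cdot\nabla\phi)f_\infty'+(\om\cdot\nabla\phi)\,\partial_r(Pf-f_\infty).
\]
The first term contributes $-K_k^{f_\infty}*\hat\phi_k$ to $\hat S_k$. The second contributes $o(t^{-3/5})$, by \eqref{T3}, \eqref{lim} and Lemma \ref{conv}(i). So does $S_1$. Proposition \ref{sharp} in the appendix then gives, for each $k\neq0$,
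\[
|k|^2\hat\phi_k+K_k^{F_\infty}*\hat\phi_k=c_*|k|^{-6/5}\hat F_{\rm in}(k,0)\,t^{-3/5}+o(t^{-3/5}).
\]

By \eqref{Pen}, \eqref{K} and the Riemann--Lebesgue lemma, $|\cD^\mu(k,z)|\geq c|k|^2$ for all $k\neq0$ and $\Re z\geq0$. By \eqref{K} and \eqref{lim}, $|\cD^{F_\infty}-\cD^\mu|\lesssim\epsilon|k|$. So Proposition \ref{volt} applies to $F_\infty$. Together with Lemma \ref{conv}(i) and \eqref{D0} it gives
\[
\lim_{t\to\infty}t^{3/5}\hat\phi_k(t)=\frac{c_*|k|^{-6/5}\hat F_{\rm in}(k,0)}{|k|^2+\kappa^2}.
\]
Since $t^{3/5}\phi$ is bounded in $H^{n+1}$, the convergence holds in $H^m$ for $m<n+1$. This proves part (3) and completes the proof of Theorem \ref{main}.\qed

\section{The proof of Theorem \ref{large}}

Uniqueness was proved in Section 1.1. For existence we regularize. Let $0<\eta\leq1$ and $\beta(r)=(r^2+\eta^2)^{-1}$. Replace $r^{-3}$ by $\beta^{3/2}$ and $E$ by $-\nabla e^{\eta\Delta}\phi$. Replace $F_{\rm in}$ by non-negative $C_c^\infty$ approximations satisfying the hypothesis uniformly.

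We have $\Delta_\om=\sum_i\Omega_i^2$ with $\Omega=v\times\nabla_v$. So the new system is a McKean--Vlasov equation with smooth, globally Lipschitz coefficients, and it has a global smooth solution $F$. Up to its total mass, $F(t)$ is the law of the process
\begin{equation}\label{sde}
dX=V\,dt,\qquad dV=\big(E(t,X)+V\times B-2\beta^{3/2}V\big)dt+\sqrt2\,\beta^{3/4}\,V\times d\mathsf W,
\end{equation}
where $\mathsf W$ is a Brownian motion in $\R^3$; compare \cite{Tyr}. It\^o's formula gives $d|V|^2=2E\cdot V\,dt$. In particular $F$ has compact support at each time.

Fix $t_*\geq1$. In this section constants may depend on $t_*$ and on the data, but not on $\eta$. The maximum principle and conservation of mass and energy give
\[
\|F\|_{L^\infty}+\iint(1+r^2)F+\|\rho\|_{L^{5/3}}\lesssim1.
\]
The kernel which gives $E$ in terms of $\rho$ is $O(|x|^{-2})$, where $|x|$ is the distance to $0$ in $\T^3$. We will use the classical inequality
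\begin{equation}\label{interp}
\big\||x|^{-2}*\varrho\big\|_{L^\infty}\lesssim\|\varrho\|_{L^{5/3}}^{5/9}\|\varrho\|_{L^\infty}^{4/9}.
\end{equation}

\subsection{A bound on the field}

\begin{prop}\label{field}
The number $\Lambda=1+\sup_{t\leq t_*}\|E(t)\|_{L^\infty}$ is bounded uniformly in $\eta$.
\end{prop}

\begin{proof}
Consider the martingale $Y_t=\int_0^t\mathbf 1_{|V|\geq1}\sqrt2\,\beta^{3/4}V\times d\mathsf W$. Its quadratic variation on $[0,t_*]$ is bounded. Call a path \emph{regular} if $|V(0)|\leq\Lambda^{1/8}$ and $\sup_{t\leq t_*}|Y_t|\leq\Lambda^{1/8}$. The other paths have probability $O(\exp(-c\Lambda^{1/4}))$. Since $|V(t)|\leq|V(0)|+t_*\Lambda$, their contribution to $\iint r^9F$ is $O(1)$. Their phase space density is at most $F$. So their spatial density is bounded in $L^4$, and their field is $O(1)$.

Let $Q$ be the essential supremum of the speeds of the regular paths on $[0,t_*]$. It is finite, and \eqref{interp} gives $\Lambda\lesssim1+Q^{4/3}$. It suffices to bound $Q$, which we may assume large.

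Put $U=Q^{1/3}$ and divide $[0,t_*]$ into equal intervals $I$ of length between $c/(2Q)$ and $c/Q$, with $c$ small. We claim that on each $I$ the velocity of a regular path varies by at most $U/10$. Its speed varies by at most $\Lambda|I|\leq U/100$. This proves the claim if $|V|\leq1$ somewhere on $I$. Otherwise \eqref{sde} bounds the variation by $(\Lambda+|B|Q+2)|I|+2\Lambda^{1/8}\leq U/10$.

Fix a regular path $(\bar X,\bar V)$. Then
\[
\int_I|E(t,\bar X)|\,dt\lesssim|I|+\int_I\mathbb E\big[\mathbf 1_{\rm regular}\,|X-\bar X|^{-2}\big]dt.
\]
Let $\ell=Q^{1/2}|V|^{-2}|V-\bar V|^{-1}$. At each time we split the expectation into three parts.

\medskip\noindent\emph{The case $\min(|V|,|V-\bar V|)\leq U$.}
These paths have spatial density $O(U^3)$. By \eqref{interp} they contribute $O(|I|U^{4/3})$.

\medskip\noindent\emph{The case $\min(|V|,|V-\bar V|)>U$ and $|X-\bar X|\leq\ell$.}
Integrate first in $x$, and use
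\[
|v|^{-2}|v-\bar V|^{-1}\leq|v|^{-3}+|v-\bar V|^{-3}.
\]
Since $|v|,|\bar V|\leq Q$, the contribution is $O(|I|Q^{1/2}\log Q)$.

\medskip\noindent\emph{The remaining case.}
Suppose that a path is in this case at some time $t_0\in I$. Let $\ell_0$ and $w_0$ be the values of $\ell$ and $V-\bar V$ at $t_0$. Throughout $I$ we have $|V|\approx|V(t_0)|$, $|V-\bar V-w_0|\leq|w_0|/5$ and $\ell\approx\ell_0$. The relative displacement over $I$ is at most $2c$, so only boundedly many lifts of $X-\bar X$ to $\R^3$ matter. Each lift advances in the direction $w_0$ with speed at least $\frac45|w_0|$. The time integral along this path is therefore at most
\[
\frac C{|w_0|}\int_\R\frac{dy}{y^2+\ell_0^2}\lesssim Q^{-1/2}|V(\inf I)|^2.
\]
Its expectation is $O(Q^{-1/2})$, by the bound on the kinetic energy.

\medskip
There are $O(Q)$ intervals. Summing over them and taking the supremum over regular paths gives
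\[
Q\lesssim\Lambda^{1/8}+Q^{4/9}+Q^{1/2}\log Q\lesssim Q^{1/2}\log Q.
\]
Hence $Q\lesssim1$.
\end{proof}

The function $C\exp(-q(r-\Lambda t)_+^2)$ is a supersolution. So $F\lesssim e^{-qr^2/2}$ and $\|\rho\|_{L^\infty}\lesssim1$ on $[0,t_*]$.

\subsection{Estimates for the derivatives}

For a large constant $K$ put
\begin{align*}
\Theta&=|\nabla_xF|^2+|\nabla_vF|^2+K\beta|\Omega F|^2,\\
\Xi&=\sum_i\big(|\nabla_x\Omega_iF|^2+|\nabla_v\Omega_iF|^2+K\beta|\Omega\Omega_iF|^2\big).
\end{align*}
The quadratic form $\Theta$ is invariant under rotations in $v$, and each $\Omega_i$ is, up to sign, the commutator of the other two. These facts give
\begin{equation}\label{rot}
|\Omega\Theta|\leq2\Theta^{1/2}\Xi^{1/2},\qquad K\beta|\Omega F|^2\leq2\Xi.
\end{equation}
Let $\mathcal P=\partial_t+v\cdot\nabla_x+(E+v\times B)\cdot\nabla_v-\beta^{3/2}\Delta_\om$. Using rotation invariance again, we find
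\[
\tfrac12\mathcal P\Theta=-\beta^{3/2}\Xi+(\beta^{3/2})'\,\partial_rF\,\Delta_\om F+\mathcal R.
\]
The remainder $\mathcal R$ comes from the commutators with $v\cdot\nabla_x+E\cdot\nabla_v$. Since $|\beta'|\leq2\beta^{3/2}$ and $r^2\beta\leq1$,
\[
|\mathcal R|\leq C_K(1+|\nabla E|)\Theta+C_K|E|\,\beta|\Omega F|\,\Theta^{1/2}.
\]
For $r\geq1$ we have $\beta|\Omega F|\leq\Theta^{1/2}$. For $r\leq1$, \eqref{rot} gives $\beta|\Omega F|\lesssim\beta^{3/4}\Xi^{1/2}$. Hence
\[
|\mathcal R|\leq\tfrac12\beta^{3/2}\Xi+C_K(1+|E|^2+|\nabla E|)\Theta.
\]

Multiply the identity for $\mathcal P\Theta$ by $w\Theta$, where $w=(1+r^2)^6$, and integrate. In the term containing $\Delta_\om F$ we integrate by parts on the sphere. By $|(\beta^{3/2})'|\leq3\beta^2$ and \eqref{rot}, that term is at most
\[
3\int w\beta^2|\Omega F|\big(|\partial_r\Omega F|\,\Theta+|\partial_rF|\,|\Omega\Theta|\big)\leq9\sqrt{2/K}\int w\beta^{3/2}\,\Xi\,\Theta.
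\]
It is absorbed when $K$ is large. So $y(t)=\int w\Theta^2$ satisfies
\[
y'\lesssim(\Lambda^2+\|\nabla E\|_{L^\infty})\,y.
\]
H\"older's inequality gives $\|\nabla\rho\|_{L^4}\lesssim y^{1/4}$. The classical logarithmic estimate
\[
\|\nabla E\|_{L^\infty}\lesssim(1+\|\rho\|_{L^\infty})\log(2+\|\nabla\rho\|_{L^4})
\]
now yields $y'\lesssim y\log(2+y)$. Thus $y$ and $\|\nabla E\|_{L^\infty}$ are bounded on $[0,t_*]$, uniformly in $\eta$.

\subsection{End of the proof}

On compact subsets of $\{v\neq0\}$, the approximations are bounded in $W^{1,4}$ and their time derivatives are bounded in $W^{-1,4}$. With the Gaussian bound, this gives a sequence $\eta\to0$ along which $F$ converges in $C([0,t_*];L^4)$ and $E$ converges uniformly, for every $t_*$. The limit solves \eqref{V}--\eqref{Po} and inherits the bounds above. By H\"older's inequality in $v$ it is a strong solution.\qed

\section{Appendix}

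\subsection{Sharpness of the rate $t^{-3/5}$}

\begin{prop}\label{sharp}
Let $u(x,v)$ be continuous, with $|u|\lesssim e^{-qr^2}$. For every $k\neq0$,
\[
\lim_{t\to\infty}t^{3/5}\int e^{tA_{k,r}}\hat u(k,v)\,dv=c_*|k|^{-6/5}\hat u(k,0).
\]
\end{prop}

\begin{proof}
Fix $k$ and let $r\leq1$. Put $h=e^{tA_{k,r}}1$, $m=Ph$ and $J=P(\om h)$. We have $\|h\|\leq1$, so \eqref{perp} gives $\|h^\perp\|=O(r^4)$. Hence
\[
m'=-irk\cdot J,\qquad J'=-2r^{-3}J-\frac{ir}3\,k\,m+O(r^4).
\]
The function $\tilde m=m-\frac i2r^4k\cdot J=m+O(r^8)$ therefore satisfies
\[
\tilde m'=-\frac{|k|^2r^5}6\,\tilde m+O(r^8),\qquad\tilde m(0)=1.
\]
It follows that $m=e^{-|k|^2r^5t/6}+O(r^3)$, uniformly in $t$.

By \eqref{s1}, the region $r\geq1$ does not contribute to the limit. In the region $r\leq1$ substitute $r=yt^{-1/5}$. For fixed $y$, $\hat u(k,r\om)\to\hat u(k,0)$ uniformly in $\om$. By \eqref{s1} the integrand is $O(y^2e^{-cy^5/2})$. Dominated convergence shows that the limit is
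\[
4\pi\,\hat u(k,0)\int_0^\infty y^2e^{-|k|^2y^5/6}\,dy=\frac{4\pi}5\,\Gamma\Big(\frac35\Big)\Big(\frac6{|k|^2}\Big)^{3/5}\hat u(k,0).\qedhere
\]
\end{proof}

\end{document}
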